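\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\dd}{\partial}
\newcommand{\dbl}{[\![}
\newcommand{\dbr}{]\!]}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Two-jet determination and linearization]{Two-jet determination and
linearization for real hypersurfaces of finite D'Angelo type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \emph{Mathematics Subject Classification.} 32H02, 32V35, 32V40}
\maketitle

\section{Introduction}

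Let $M$ be a $C^\infty$ real hypersurface through the origin of $\C^N$,
$N=n+1\ge2$, let $r$ be a local defining function, and let $\rho(Z,\bar Z)$ be
its Taylor series at $0$. One says that $M$ is of \emph{finite D'Angelo type}
at $0$ if $\ord(r\circ\gamma)/\ord\gamma$ is bounded as $\gamma$ runs over the
germs of nonconstant holomorphic curves through $0$. For real-analytic $M$ this
means that no complex curve through $0$ lies in $M$ (see \cite{DA}), and it
holds at every point of a compact real-analytic hypersurface in $\C^N$
\cite{DF}.

The local automorphisms fixing a strictly pseudoconvex point of a real-analytic
hypersurface are very rigid. They are determined by their $2$-jets, and unless
the hypersurface is spherical they form a compact group which is linear in
suitable coordinates. In this paper we prove the corresponding statements for
all hypersurfaces of finite D'Angelo type, in all dimensions and without any
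pseudoconvexity assumption. The role of the sphere is taken by the weighted
homogeneous polynomial hypersurfaces. The proofs are based on the motion of the
formal Segre varieties of $M$ under a one-parameter group.

Let $M'$ be a second hypersurface through $0$, with series $\rho'$. A
\emph{formal equivalence} from $M$ to $M'$ is an invertible formal mapping
$H\colon(\C^N,0)\to(\C^N,0)$ such that $\rho(Z,\zeta)$ divides
$\rho'(H(Z),\bar H(\zeta))$ in $\C\dbl Z,\zeta\dbr$. Examples are local
biholomorphisms $(M,0)\to(M',0)$ and Taylor series of smooth CR
diffeomorphisms. Our first result is the following.

\begin{Thm}\label{jets}
Let $M\subset\C^N$ be a smooth real hypersurface of finite D'Angelo type at
$0$. Two formal equivalences from $M$ to a hypersurface $M'$ which have the
same $2$-jet at $0$ are equal.
\end{Thm}

We write $\Aut(M,0)$ for the group of formal equivalences of $M$ with itself,
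with the topology of convergence of Taylor coefficients. By a \emph{model} we
mean a hypersurface
\begin{equation}\label{model}
\im w=P(z,\bar z),\qquad (z,w)\in\C^n\times\C,
\end{equation}
where $P$ is a real polynomial without pluriharmonic terms, which is invariant
under the dilations
$\delta_t(z,w)=(t^{1/k_1}z_1,\dots,t^{1/k_n}z_n,tw)$, $t>0$, for some integers
$k_j\ge2$. The model is \emph{balanced} if $P(z,\bar z)>0$ for $z\ne0$ and
there are positive integers $m_j$ such that every monomial
$z^\alpha\bar z^\beta$ of $P$ satisfies
\begin{equation}\label{balanced}
\sum_j\alpha_j/m_j=\sum_j\beta_j/m_j=1.
\end{equation}
A balanced model has the automorphisms
\begin{equation}\label{moebius}
(z,w)\mapsto\Big(\frac{z_1}{(1-tw)^{1/m_1}},\dots,
\frac{z_n}{(1-tw)^{1/m_n}},\frac w{1-tw}\Big),\qquad t\in\R,
\end{equation}
which are tangent to the identity. Thus the order $2$ in Theorem \ref{jets} is
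optimal. The next theorem shows that there are no other examples of this kind.

\begin{Thm}\label{structure}
Let $M\subset\C^N$ be a smooth real hypersurface of finite D'Angelo type at
$0$.
\begin{enumerate}
\item[(i)] If $M$ is not formally equivalent to a model, then $\Aut(M,0)$ is
compact. In suitable formal coordinates all its elements have the form
$(z,w)\mapsto(Uz,\pm w)$ with $U$ unitary.
\item[(ii)] If $M$ is formally equivalent to a model, but not to a balanced
one, then $\Aut(M,0)$ is the direct product of a compact group and the group of
dilations. In suitable formal coordinates all its elements are linear.
\end{enumerate}
Consequently $\Aut(M,0)$ is noncompact if and only if $M$ is formally
equivalent to a model. It is linearizable if and only if its elements are
determined by their $1$-jets, and this is so if and only if $M$ is not formally
equivalent to a balanced model.
\end{Thm}

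For a merely smooth $M$ these are statements about Taylor series. In the
real-analytic case we have more.

\begin{Thm}\label{analytic}
Let $M\subset\C^N$ be a real-analytic hypersurface containing no complex curve
through $0$. Then Theorem $\ref{structure}$ holds with biholomorphic
equivalences, biholomorphic automorphisms and holomorphic coordinates in place
of formal ones.
\end{Thm}

We also obtain a boundary form of Cartan's uniqueness theorem, with an order
that does not depend on the domain.

\begin{Cor}\label{cartan}
Let $\Omega\subset\C^N$ be a bounded domain with smooth real-analytic boundary,
and let $p\in\dd\Omega$. If an automorphism $F$ of $\Omega$ is smooth up to the
boundary near $p$ and $F(Z)=Z+o(|Z-p|^2)$, then $F$ is the identity.
\end{Cor}

The hypothesis cannot be weakened to finite type in the sense of Kohn and
Bloom--Graham, even if essential finiteness is added. The hypersurface
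$\im w=\re(z_1\bar z_2^k)$ has both properties, and it admits the automorphism
$(z_1+iz_2^k,z_2,w)$, where $k$ is arbitrary.

For Levi nondegenerate hypersurfaces, determination by $2$-jets is contained in
the work of Chern--Moser \cite{CM}. In the strictly pseudoconvex case Theorem
\ref{analytic} is due to Beloshapka \cite{Be}, Loboda \cite{Lo}, Vitushkin (see
\cite{Vi}) and Kruzhilin--Loboda \cite{KL}. For $N=2$, Theorem \ref{jets} is due
to Ebenfelt--Lamel--Zaitsev \cite{ELZ}, and the stability groups were described
by Kol\'a\v r \cite{Ko1}, \cite{Ko2}.

In higher dimensions, the iterated Segre mappings of
Baouendi--Ebenfelt--Rothschild \cite{Dyn} lead to determination by a jet of some
order, which depends on $M$ and on the point. We refer to \cite{MA},
\cite{JAMS}, to Juhlin \cite{Ju}, and to the survey \cite{LM2}. Lamel--Mir
\cite{LM1} showed that this order is bounded on each compact real-analytic
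hypersurface. Explicit orders have been obtained under nondegeneracy
assumptions on a weighted homogeneous approximation of $M$. See
Kol\'a\v r--Meylan--Zaitsev \cite{KMZ} for weighted jets, Kim--Kol\'a\v r
\cite{KK} for $2$-jets in the pseudoconvex case, and \cite{Al} for recent work
with stationary discs. Finite D'Angelo type does not imply such assumptions. For
instance, the homogeneous part $\im w=|z_1^2-z_2^3|^2$ of
$\im w=|z_1^2-z_2^3|^2+|z_1|^6$ has an infinite dimensional automorphism group.
To our knowledge no order independent of $M$ was known for any $N\ge3$.
Balanced polynomials also occur in the work of Bedford--Pinchuk \cite{BP} on
domains with noncompact automorphism group.

The main step of the paper is Theorem \ref{formal}, which shows that a single
nontrivial unipotent automorphism forces $M$ to be a balanced model. No weights
are chosen in advance: they are constructed from the automorphism. Three
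ingredients come from earlier work. Lemma \ref{rational} is a case of the
rational dependence on jets established in \cite{MA}. The quotient space in
\S\ref{sec-rigid} is the cokernel of the Chern--Moser operator of \cite{CM} and
\cite{KMZ}. Lemma \ref{hyperbolic} is a formal counterpart of the theorem of
Kim--Yoccoz \cite{KY} on CR contractions.

\section{Preliminaries and the main result for formal hypersurfaces}
\label{sec-prelim}

A bar over a power series denotes conjugation of its coefficients. A series
$h(Z,\zeta)$ is \emph{real} if $h(Z,\zeta)=\bar h(\zeta,Z)$. A \emph{formal
hypersurface} $\M$ is given by an ideal $(\rho)\subset\C\dbl Z,\zeta\dbr$ with
$\rho$ real, $\rho(0)=0$ and $d\rho(0)\ne0$. By a \emph{curve} we always mean a
tuple of formal series in one variable without constant terms. We say that $\M$
\emph{contains no curve} if $\rho(\gamma(s),\bar\gamma(s'))\ne0$ in
$\C\dbl s,s'\dbr$ for every curve $\gamma\ne0$. By truncating $\gamma$, one sees
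that the formal hypersurface attached to a point of finite D'Angelo type
contains no curve.

A formal vector field $X=\sum a_j(Z)\dd_{Z_j}$ is \emph{nilpotent} if it
vanishes at $0$ and its linear part is nilpotent. Put
$\bar X=\sum\bar a_j(\zeta)\dd_{\zeta_j}$. We call $X$ an \emph{infinitesimal
automorphism} of $\M$ if
\begin{equation}\label{tangent}
(X+\bar X)\rho=c\rho
\end{equation}
for some series $c$, which is then real.

\begin{Thm}\label{formal}
Let $\M$ be a formal hypersurface containing no curve, and let $X\ne0$ be a
nilpotent infinitesimal automorphism of $\M$. Then the $2$-jet of $X$ at $0$ is
not zero, and $\M$ is formally equivalent to a balanced model.
\end{Thm}

We shall use the following standard facts about a power series ring
$\C\dbl x\dbr$ with maximal ideal $\m$.
\begin{enumerate}
\item[(F1)] If $\p\ne\m$ is prime and $h\notin\p$, there is a nonzero curve on
which $\p$ vanishes and $h$ does not. Any curve can be changed, by terms of
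arbitrarily high order, so that a given nonzero series does not vanish on it.
\item[(F2)] In a Noetherian $\mathbb Q$-algebra, a derivation which preserves an
ideal preserves its minimal primes \cite{Se}. In particular, if $V$ is a formal
vector field and $h\ne0$ divides $Vh$, then each irreducible factor $\psi$ of
$h$ divides $V\psi$.
\item[(F3)] If $q_1,\dots,q_e$ generate an $\m$-primary ideal, then
$\C\dbl x\dbr$ is finite over the ring of power series in the $q_i$. Hence a
formal vector field annihilating all the $q_i$ is zero.
\item[(F4)] A formal vector field vanishing at $0$, or an invertible formal
mapping, has a Jordan decomposition which induces the usual one on each
$\C\dbl x\dbr/\m^k$. The semisimple part is linear and diagonal in suitable
coordinates. An invariant ideal is invariant under both parts, and contains the
components of its elements in the eigenspaces of the semisimple part. A mapping
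with unipotent linear part is $\exp X$ for a unique nilpotent $X$. This $X$
preserves the same ideals, and the Taylor coefficients of $\exp tX$ are
polynomials in $t$.
\end{enumerate}

From now until the end of \S\ref{sec-rigid}, $\M$ and $X$ are as in Theorem
\ref{formal}. We take formal normal coordinates $Z=(z,w)$, $\zeta=(\chi,\tau)$
(see \cite{Book}, Chapter IV), so that
\begin{equation}\label{normal}
\rho=\frac{w-\tau}{2i}-\Phi\Big(z,\chi,\frac{w+\tau}2\Big),\qquad
\Phi(z,0,u)=\Phi(0,\chi,u)=0.
\end{equation}
This form is preserved by changes of the coordinates $z$ alone, and by the
substitution of $(-w,-\rho)$ for $(w,\rho)$. The Segre variety of the origin is
$\{w=0\}$. We denote its ring $\C\dbl z\dbr$ by $R$ and the maximal ideal of $R$
by $\m$. The real series
\[
\varphi(z,\chi)=\Phi(z,\chi,0)
\]
vanishes for $z=0$ and for $\chi=0$. Since $\M$ contains no curve,
\begin{equation}\label{aniso}
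\varphi(\gamma(s),\bar\gamma(s'))\ne0\quad
\text{for every curve $\gamma\ne0$ in $\C^n$.}
\end{equation}
Let $I\subset\m$ be the ideal generated by the coefficients of $\varphi$ as a
series in $\chi$. It does not change when $\varphi$ is multiplied by a unit, and
it is $\m$-primary by \eqref{aniso} and (F1).

Solve $\rho=0$ in the form $w=Q(z,\chi,\tau)$. The second iterated Segre mapping
of \cite{Dyn} is then $v^2(\chi,z)=(z,Q(z,\chi,0))$. The series $Q(z,\chi,0)$ is
a unit times $\varphi$, and $Q_z(0,\chi,0)=2i\varphi_z(0,\chi)$. We write
\begin{equation}\label{qalpha}
Q(z,\chi,0)=\sum_{|\alpha|\ge1}\bar q_\alpha(\chi)z^\alpha .
\end{equation}
As $\varphi$ is real, it is a unit times $\sum q_\alpha(z)\chi^\alpha$. So the
$q_\alpha$ generate $I$.

Given positive integers $m_1,\dots,m_n$, we assign the weight $1/m_j$ to $z_j$
and $\chi_j$, the weight $2$ to $w$ and $\tau$, and the opposite weights to the
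corresponding derivations. We put
\[
E=\sum_j\frac1{m_j}z_j\dd_{z_j},\qquad \rho_0=\frac{w-\tau}{2i}-P(z,\chi).
\]
We say that $(\M,X)$ is \emph{prepared} if there are coordinates, integers
$m_j$, and a balanced model $\rho_0=0$ with these $m_j$, such that
$\rho=\rho_0+(\text{terms of weight}>2)$ and the part of lowest weight of $X$
is a nonzero real multiple of one of the fields
\begin{align}
X_1&=2iz_1(E+w\dd_w)+w\dd_{z_1},\label{X1}\\
X_2&=w(E+w\dd_w).\label{X2}
\end{align}
In the case \eqref{X1} we also require that $m_1=1$ and that $P-z_1\chi_1$ be
independent of $z_1$ and $\chi_1$. Thus $X_k$ has weight $k$.

In \S\S\ref{sec-motion}--\ref{sec-fixed} we show that $(\M,X)$ is prepared. In
\S\ref{sec-rigid} we remove the terms of higher weight from $\rho$.

\section{Motion of the Segre varieties under a nilpotent vector field}
\label{sec-motion}

Write $X=f(z,w)\cdot\dd_z+g(z,w)\dd_w$. For $\chi=0$, equation \eqref{tangent}
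reads
\begin{equation}\label{chi0}
g(z,w)-\bar g(0,\tau)-2i\,\Phi_\chi\Big(z,0,\frac{w+\tau}2\Big)\cdot
\bar f(0,\tau)=c(z,w,0,\tau)(w-\tau).
\end{equation}
Taking $\tau=0$, we find that $w$ divides $g$. Set
\[
D=f(z,0)\cdot\dd_z,\qquad A=f_z(0),\qquad b=f_w(0),\qquad
c_0(z,\chi)=c(z,0,\chi,0).
\]
Since $X$ is nilpotent, $A$ is nilpotent and $g_w(0)=0$. Define
\begin{equation}\label{muj}
\mu_j(z)=2i\,\varphi_\chi(z,0)\cdot\overline{A^{j-1}b}\in\m,\qquad j\ge1.
\end{equation}
Only finitely many $\mu_j$ are nonzero. Restricting \eqref{tangent} to
$w=\tau=0$, and differentiating \eqref{chi0} in $\tau$ at $w=\tau=0$, we get
\begin{equation}\label{Dphi}
(D+\bar D)\varphi=c_0\varphi,\qquad c_0(z,0)=\mu_1(z),\qquad
c_0(0,\chi)=\bar\mu_1(\chi).
\end{equation}
The terms of the first identity which are linear in $\chi$ give
\begin{equation}\label{Dmu}
D\mu_j=\mu_1\mu_j-\mu_{j+1}.
\end{equation}
For $h\in R$ we write $e^{tD}h=\sum_jt^jD^jh/j!$, and we put
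\[
\mu(t,z)=1+\sum_{j\ge1}\frac{(-t)^j}{j!}\mu_j(z)\in R[t].
\]

\begin{Lem}\label{rational}
For each $\alpha$ there is an integer $\nu\ge0$ such that
$\mu^\nu e^{tD}q_\alpha\in R[t]$.
\end{Lem}

\begin{proof}
For real $t$, the mapping $\exp tX=(f^t,g^t)$ preserves $\M$ and $\{w=0\}$.
Hence
\begin{equation}\label{segre}
g^t(v^2(\chi,z))=\sum_\alpha\bar q_\alpha\big(\bar f^t(\chi,0)\big)\,
\big(f^t(v^2(\chi,z))\big)^\alpha .
\end{equation}
Regard $f^t\circ v^2$ and $g^t\circ v^2$ as series in $z$. They have no constant
terms, and by (F4) their coefficients lie in $\C\dbl\chi\dbr[t]$. We have
$f^t_z(0)=e^{tA}$ and $f^t_w(0)=\int_0^te^{sA}b\,ds$. So the Jacobian determinant
of $f^t\circ v^2$ with respect to $z$ at $z=0$ equals
\[
1+2i\,\varphi_z(0,\chi)\cdot\int_0^te^{-sA}b\,ds=\bar\mu(t,\chi).
\]
The mapping $z\mapsto f^t(v^2(\chi,z))$ can therefore be inverted over the ring
$\C\dbl\chi\dbr[t][1/\bar\mu]$. By \eqref{segre}, each
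$\bar q_\alpha(\bar f^t(\chi,0))$ belongs to this ring. Conjugation gives the
lemma.
\end{proof}

The next proposition is the central estimate of the paper. It says that an orbit
of $D$ which starts near the origin stays near the origin for as long as the
denominator $\mu$ stays close to $1$.

\begin{Pro}\label{estimate}
Let $y$ be a curve in $\C^n$ and $\theta>0$ a rational number such that
$\ord(\mu_j\circ y)\ge j\theta$ for all $j\ge1$. Then
\[
\ord\big((D^jh)\circ y\big)>j\theta\qquad\text{for all }h\in\m,\ j\ge1.
\]
\end{Pro}

\section{Proof of Proposition \ref{estimate}}

Choose finitely many of the $q_\alpha$ which generate $I$, and call them
$q_1,\dots,q_e$. By Lemma \ref{rational}, for some $\nu$ we have finite sums
\begin{equation}\label{Nij}
\mu^\nu e^{tD}q_i=\sum_jN_{ij}(z)t^j .
\end{equation}
Here $N_{ij}\in\m$, because $D$ preserves $\m$. Let
\[
\theta_0=\min\Big(\theta,\ \min_{i,\ j\ge1}\frac{\ord(N_{ij}\circ y)}j\Big)
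=\frac kl,
\]
with $k,l$ positive integers. We rescale time by $t=s\eta^{-k}$. That is, we
consider the homomorphism of $\C$-algebras
\[
\Theta\colon R\to\C(\!(\eta)\!)\dbl s\dbr,\qquad
\Theta(h)=\sum_{j\ge0}\frac{s^j\eta^{-kj}}{j!}(D^jh)(y(\eta^l)).
\]
It satisfies
\begin{equation}\label{ThetaD}
\eta^k\dd_s\Theta(h)=\Theta(Dh).
\end{equation}
Put $\mathcal O=\C\dbl s,\eta\dbr$. By the choice of $\theta_0$, the series
$\mu(s\eta^{-k},y(\eta^l))$ is a unit of $\mathcal O$, and by \eqref{Nij} each
$\Theta(q_i)$ lies in the maximal ideal of $\mathcal O$.

\begin{Lem}\label{integral}
$\Theta(R)\subset\mathcal O$.
\end{Lem}

\begin{proof}
If $h\in\m^d$, the coefficient of $s^j$ in $\Theta(h)$ has order at least $d-kj$
in $\eta$. It follows by truncation that
$\Theta(G(q_1,\dots,q_e))=G(\Theta q_1,\dots,\Theta q_e)\in\mathcal O$ for every
power series $G$. By (F3), every element of $\Theta(R)$ is integral over
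$\mathcal O$.

Let $K$ be the fraction field of $\mathcal O$, and $K'$ the algebraic extension
of $K$ generated by $\Theta(R)$. Fix $h\in R$ and put $h_j=\dd_s^j\Theta(h)$. By
\eqref{ThetaD}, $h_j$ lies in $K'$ and is integral over the normal ring
$\mathcal O[1/\eta]$. Its minimal polynomial over $K$ therefore has coefficients
in $\mathcal O[1/\eta]$.

Now $K$ is contained in the algebraically closed field of Puiseux series in
$\eta$ over an algebraic closure of $\C(\!(s)\!)$. On this field $\dd_s$ acts
coefficientwise. Any $K$-embedding of $K'$ into it commutes with $\dd_s$, since
a derivation extends uniquely to an algebraic extension. The image of the
integral element $\Theta(h)$ involves no negative powers of $\eta$, so neither
does the image of $h_j$. Hence the coefficients of the minimal polynomial of
$h_j$ have no pole along $\eta=0$, and they lie in $\mathcal O$.

Setting $s=0$, we see that $h_j|_{s=0}\in\C(\!(\eta)\!)$ is integral over
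$\C\dbl\eta\dbr$, and thus belongs to $\C\dbl\eta\dbr$. As this holds for all
$j$, we have $\Theta(h)\in\mathcal O$.
\end{proof}

Consequently $\Theta(h)=h\circ\Gamma$ for a formal mapping
$\Gamma(s,\eta)\colon(\C^2,0)\to(\C^n,0)$.

\begin{Lem}\label{limit}
The curve $\gamma(s)=\Gamma(s,0)$ is zero.
\end{Lem}

\begin{proof}
Let $G(s,s',\eta)$ and $C(s,s',\eta)$ be obtained by substituting
$(\Gamma(s,\eta),\bar\Gamma(s',\eta))$ in $\varphi$ and $c_0$. By \eqref{Dphi}
and \eqref{ThetaD},
\[
\eta^k(\dd_s+\dd_{s'})G=CG .
\]
Suppose that $\gamma\ne0$. Then $G_0=G|_{\eta=0}$ is not zero, by \eqref{aniso}.
So $\eta^k$ divides $C$, and $(\dd_s+\dd_{s'})G_0$ is a multiple of $G_0$. On the
other hand, $G_0(s,0)=\varphi(\gamma(s),0)=0$. Thus $G_0$ vanishes to some exact
order $d\ge1$ along $s'=0$, and $(\dd_s+\dd_{s'})G_0$ vanishes there to the exact
order $d-1$. This is a contradiction.
\end{proof}

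By Lemma \ref{limit}, $\Theta(\m)\subset\eta\,\mathcal O$. In other words,
$\ord((D^jh)\circ y)>j\theta_0$ for all $h\in\m$ and all $j$. Applying the
inclusion to the $q_i$ and using \eqref{Nij}, we also get
$\ord(N_{ij}\circ y)>j\theta_0$ for all $i,j$. Hence $\theta_0=\theta$, and
Proposition \ref{estimate} is proved.\hfill$\square$

\section{Construction of the weights}\label{sec-weights}

\begin{Lem}\label{euler}
Let $\Sigma\subset\C^n$ be a formal manifold to which $D$ is tangent. Assume
that $\mu_j|_\Sigma=0$ for $j\ge2$ and that $a=\mu_1|_\Sigma\ne0$. Then there
are coordinates $x$ on $\Sigma$, with conjugate variables $x'$, and positive
integers $m_j$ such that the following hold, $x_j$ and $x_j'$ having weight
$1/m_j$.
\begin{enumerate}
\item[(i)] $D|_\Sigma=aE$ and $Ea=a$, where $E=\sum m_j^{-1}x_j\dd_{x_j}$.
\item[(ii)] Each monomial of the restriction $\varphi(x,x')$ has weight at least
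$1$ in $x$ and at least $1$ in $x'$.
\item[(iii)] The sum $P$ of the terms of weight $1$ in both $x$ and $x'$
satisfies $P(\xi,\bar\xi)\ne0$ for all $\xi\ne0$.
\end{enumerate}
\end{Lem}

\begin{proof}
We restrict all objects to $\Sigma$ without changing the notation.

We first show that $a$ divides $D$. Let $h$ be a coordinate function with
$Dh\ne0$. By Proposition \ref{estimate},
\begin{equation}\label{strict}
\ord(Dh\circ y)>\ord(a\circ y)
\end{equation}
for every curve $y$ in $\Sigma$ with $a\circ y\ne0$. Write $Dh/a=h_1/a_1$ in
lowest terms, and suppose that $a_1$ is not a unit. Then there is a curve on
which $a_1$ vanishes and $h_1$ does not: take the zero curve if $h_1$ is a unit,
and use (F1) otherwise. A change of this curve by terms of high order gives $y$
with $a\circ y\ne0$ and $\ord(a_1\circ y)>\ord(h_1\circ y)$, contrary to
\eqref{strict}. So $D=aE$ for a formal vector field $E$. We have $E(0)=0$ by
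\eqref{strict}, and $Ea=a$ by \eqref{Dmu}.

By induction, $D^j=a^jE(E+1)\cdots(E+j-1)$. Since $\mu=1-ta$, the coefficient of
$t^j$ in $\mu^\nu e^{tD}q_\alpha$ is
\[
\frac{a^j}{j!}(E-\nu)(E-\nu+1)\cdots(E-\nu+j-1)\,q_\alpha .
\]
By Lemma \ref{rational} this vanishes for some $\nu$ and $j$. Thus each
$q_\alpha$ is a finite sum of eigenvectors of $E$ with integer eigenvalues. The
nilpotent part of $E$ annihilates all the $q_\alpha$, so it is zero by (F3). We
may therefore choose coordinates in which $E=\sum\lambda_jx_j\dd_{x_j}$.

Next let $\gamma\ne0$ be a curve with $a\circ\gamma=0$, which is invariant in the
sense that $(Eh)\circ\gamma=\lambda s\dd_s(h\circ\gamma)$ for all $h$ and some
constant $\lambda$. Let $g_0$ be the homogeneous part of lowest degree of
$\varphi(\gamma(s),\bar\gamma(s'))$. We claim that
\begin{equation}\label{fixedcurve}
\lambda s\dd_sg_0=g_0 .
\end{equation}
Put $G(x,s')=\varphi(x,\bar\gamma(s'))\ne0$. The field $\bar D$ vanishes along
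$\bar\gamma$, so \eqref{Dphi} gives $aEG=c_0(x,\bar\gamma(s'))G$. By (F2), each
irreducible factor $\psi$ of $G$ divides $aE\psi$. If $\psi$ does not divide $a$,
it divides $E\psi$. If $\psi$ divides $a$, the same conclusion follows from
$Ea=a$ and (F2). Hence $EG=CG$ for some series $C$. From
$aC=c_0(x,\bar\gamma(s'))$ we get $C(x,0)=1$. Substituting $x=\gamma(s)$ and
taking the terms of lowest degree, we obtain \eqref{fixedcurve}.

Consider the $x_j$-axis. If $a$ vanishes on it, \eqref{fixedcurve} shows that
$\lambda_j=1/m_j$ for a positive integer $m_j$. If not, this follows from
$Ea=a$. So (i) holds. The monomials of the $q_\alpha$ now have positive integer
weights. Since $\varphi$ is real and is a unit times
$\sum q_\alpha(z)\chi^\alpha$, we get (ii).

To prove (iii), let $m$ be a common multiple of the $m_j$, let $\xi\ne0$, and
let $\gamma(s)=(s^{m/m_j}\xi_j)_j$. This curve is invariant, with $\lambda=1/m$.
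By (ii) and \eqref{aniso},
\[
\varphi(\gamma(s),\bar\gamma(s'))=s^ms'^m\,u(s,s'),\qquad u\ne0,\qquad
u(0)=P(\xi,\bar\xi).
\]
Let $u_0$ be the homogeneous part of lowest degree of $u$. It is real, so it
suffices to show that it does not depend on $s$. If $a\circ\gamma=0$, this is
\eqref{fixedcurve}. Otherwise we rescale $s$ so that $a\circ\gamma=s^m$. Then
\eqref{Dphi} becomes
\[
(s^{m+1}\dd_s+s'^{m+1}\dd_{s'})u=Bu,\qquad
B=m\big(c_0(\gamma(s),\bar\gamma(s'))-s^m-s'^m\big),
\]
and $B$ is divisible by $ss'$. The equation shows that $B$ has order at least
$m$, and that its part $B_m$ of degree $m$ satisfies
\[
(s^{m+1}\dd_s+s'^{m+1}\dd_{s'})u_0=B_mu_0 .
\]
If $u_0$ had degree $d>0$ in $s$, the left side would have degree $d+m$ in $s$,
and the right side at most $d+m-1$. This proves (iii).
\end{proof}

\begin{Lem}\label{Azero}
$A=0$. In particular, $\mu_j=0$ for $j\ge2$.
\end{Lem}

\begin{proof}
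Let $L(\xi,\xi')=\sum\varphi_{z_j\chi_k}(0)\,\xi_j\overline{\xi'_k}$ be the Levi
form. From \eqref{muj} and the quadratic terms of \eqref{Dphi} we have
\[
d\mu_j(0)\xi=2iL(\xi,A^{j-1}b),\qquad L(A\xi,\xi')+L(\xi,A\xi')=0.
\]
Suppose that $A^r\ne0$ and $A^{r+1}=0$ with $r\ge1$. Take any $\xi$ with
$A^r\xi\ne0$, and let $y(\varepsilon)=\varepsilon\xi$. For some coordinate
function $h$ we have $\ord((D^rh)\circ y)=1$. So the hypothesis of Proposition
\ref{estimate} fails for $\theta=1/r$, and there is $j\le r+1$ with
$1\le\ord(\mu_j\circ y)<j/r$. This forces $j=r+1$ and $\ord(\mu_j\circ y)=1$,
that is, $L(\xi,A^rb)\ne0$. In particular $A^rb\ne0$. We may thus take $\xi=b$,
and we obtain $L(b,A^rb)\ne0$.

It follows that $L(A^ib,A^jb)$ is zero for $i+j>r$ and nonzero for $i+j=r$. So
$d\mu_1(0),\dots,d\mu_{r+1}(0)$ are linearly independent. The equations
$\mu_2=\dots=\mu_{r+1}=0$ define a formal manifold $\Sigma$, which by
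\eqref{Dmu} satisfies the hypotheses of Lemma \ref{euler}. The vector
$\xi_0=A^rb$ belongs to $T_0\Sigma$, and $d\mu_1(0)\xi_0\ne0$. Moreover $\xi_0$
is in the kernel of $L|_{T_0\Sigma}$, because
$2iL(\cdot,\xi_0)=d\mu_{r+1}(0)$.

On the other hand, by Lemma \ref{euler} (ii) and (iii), the form
$L|_{T_0\Sigma}$ involves only the coordinates of weight $1$, and it is definite
in these coordinates. Its kernel is therefore spanned by the axes with $m_j>1$.
Since $Ea=a$, the form $da(0)$ vanishes on these axes. This contradicts
$d\mu_1(0)\xi_0\ne0$.
\end{proof}

\begin{Pro}\label{caseone}
If $\mu_1\ne0$, then the $1$-jet of $X$ is not zero and $(\M,X)$ is prepared.
\end{Pro}

\begin{proof}
We have $b\ne0$, which gives the first assertion. By Lemma \ref{Azero} we may
apply Lemma \ref{euler} with $\Sigma=\C^n$, and we take its coordinates as the
coordinates $z$. The polynomial $P$ has constant sign on the connected set
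$\C^n\setminus\{0\}$. After replacing $w$ by $-w$ if necessary, it is positive
there. By \eqref{normal}, $\rho-\rho_0$ has only terms of weight $>2$.

Let $b'$ be the projection of $b$ on the coordinates of weight $1$. By Lemma
\ref{euler} (i) and (ii), $\mu_1=2iP_\chi(z,0)\cdot\overline{b'}$, so $b'\ne0$.
By \eqref{chi0} and \eqref{Dphi}, $g_w(z,0)=\mu_1$. Hence the part of lowest
weight of $X$ is
\[
\mu_1(E+w\dd_w)+w\,b'\cdot\dd_z .
\]
Multiply $X$ by a positive number so that $P(b',\overline{b'})=1$, and make a
linear change among the coordinates of weight $1$ so that
$b'\cdot\dd_z=\dd_{z_1}$. With $z'=(z_2,\dots,z_n)$, we then have
\[
P=(z_1+h(z'))(\chi_1+\bar h(\chi'))+P'(z',\chi'),
\]
where $h$ has weight $1$. Taking $z_1+h(z')$ as the new first coordinate leaves
$E$ and $\dd_{z_1}$ unchanged. It gives $\mu_1=2iz_1$, and hence \eqref{X1}.
\end{proof}

\section{Vector fields vanishing on the Segre variety of the origin}
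\label{sec-fixed}

The case $\mu_1=0$ rests on the following lemma. The idea of its proof is that
the hypersurfaces $\varphi(\cdot,\chi)=0$ cut out a Zariski dense family of
invariant curves through the origin.

\begin{Lem}\label{logarithmic}
Let $V$ be a formal vector field in $z$ such that $V\varphi=C\varphi$ with
$C(z,0)=0$. Then $V=0$.
\end{Lem}

\begin{proof}
The terms of $\varphi$ of lowest degree in $\chi$ are annihilated by $V$. So
there is $\psi\in\m$, $\psi\ne0$, with $V\psi=0$. Suppose that $Vz_1\ne0$, say,
and put $h=\psi\,Vz_1\in\m$. Let $R_j=\C\dbl z,\chi^1,\dots,\chi^j\dbr$, where
the $\chi^i$ are independent copies of $\chi$. The ideal $\m R_j$ is a prime of
height $n$. We claim that for $0\le j\le n-1$ there is a $V$-invariant prime
$\p_j\subset\m R_j$ of height $j$ with $h\notin\p_j$.

Take $\p_0=(0)$. Suppose that $\p_j$ has been found for some $j\le n-2$, and put
$\varphi_*=\varphi(z,\chi^{j+1})$. If $\mathfrak q\subset R_j$ is a prime of
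height less than $n$, then $\mathfrak qR_{j+1}$ is a prime of the same height.
It does not contain $\varphi_*$, since $\mathfrak q$ cannot contain the
$\m$-primary ideal $I$. Let $\p_{j+1}\subset\m R_{j+1}$ be a minimal prime of
$\p_jR_{j+1}+(\varphi_*)$. It has height $j+1$, and it is invariant by (F2). If
it contained $h$, it would contain a minimal prime $\mathfrak q\subset R_j$ of
$\p_j+(h)$. As $\mathfrak q$ has height $j+1<n$, we would get
$\varphi_*\in\p_{j+1}=\mathfrak qR_{j+1}$, which is impossible. This proves the
claim.

Localize $R_{n-1}/\p_{n-1}$ at $\m R_{n-1}$, complete, and divide by a minimal
prime of dimension one. We obtain a complete local domain $B$ of dimension one
which contains $R_{n-1}/\p_{n-1}$. It is a quotient of $K\dbl z\dbr$, where $K$
is the fraction field of $\C\dbl\chi^1,\dots,\chi^{n-1}\dbr$. By (F2), $V$
induces a continuous $K$-linear derivation of $B$. The image of $\psi$ is a
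nonzero element of the maximal ideal, so $B$ is finite over $K\dbl\psi\dbr$.
Since $V$ vanishes on this subring, it vanishes on $B$. Then $h=0$ in $B$, a
contradiction.
\end{proof}

\begin{Pro}\label{casetwo}
If $\mu_1=0$, then the $2$-jet of $X$ is not zero and $(\M,X)$ is prepared.
\end{Pro}

\begin{proof}
By \eqref{Dmu} all the $\mu_j$ vanish. Proposition \ref{estimate} then applies
to every $y$ and every $\theta$, so $D=0$. Hence $X=w^lY$, where $l\ge1$ and
$Y=f_1\cdot\dd_z+g_1\dd_w$ is not divisible by $w$. In the ring
$\C\dbl Z,\zeta\dbr/(\rho)=\C\dbl z,\chi,\tau\dbr$ we have
$w^lY\rho=-\tau^l\bar Y\rho$. The prime element $\tau$ does not divide
$w=Q(z,\chi,\tau)$, because $\varphi\ne0$. So there are series $h,C,C'$ in
$(Z,\zeta)$ with
\begin{equation}\label{Yrho}
Y\rho=\tau^lh+C\rho,\qquad \bar Y\rho=-w^lh+C'\rho .
\end{equation}
Setting $w=0$ and $\chi=0$ in the first identity gives
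\begin{equation}\label{Ch}
g_1(z,0)=0,\qquad C(z,0,0,\tau)=2i\,\tau^{l-1}h(z,0,0,\tau).
\end{equation}
In particular $V=f_1(z,0)\cdot\dd_z$ is not zero. Setting $w=\tau=0$ in
\eqref{Yrho} gives
\begin{equation}\label{Vphi}
V\varphi=C_0\varphi,\qquad \bar V\varphi=C_0'\varphi,
\end{equation}
where $C_0(z,\chi)$ and $C_0'(z,\chi)$ are the restrictions of $C$ and $C'$. Thus
$V$ preserves $I$. By (F2) it preserves $\m$, so $Y(0)=0$.

By Lemma \ref{logarithmic}, $C_0(z,0)\ne0$. In view of \eqref{Ch}, we must have
$l=1$. The second identity in \eqref{Yrho}, at $\zeta=0$, gives
$C'(Z,0)=2ih(Z,0)$. Therefore $C_0'(z,0)=C_0(z,0)$. Now take the terms of lowest
degree $d$ in $\chi$ in the second identity of \eqref{Vphi}. They show that
$C_0'(z,0)$ is an eigenvalue of the linear part of $\bar V$, acting on
homogeneous polynomials of degree $d$ in $\chi$. So $C_0'(z,0)$ is a constant
$\lambda\ne0$. In particular the linear part of $V$ is not zero, and the $2$-jet
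of $X=wY$ is not zero.

Choose the coordinates $z$ so that the semisimple part of $V/\lambda$ is
$E=\sum\lambda_jz_j\dd_{z_j}$. By (F4), the ideal $(\varphi)$ is invariant under
$E$ and $\bar E$. The homogeneous part of lowest degree of $\varphi$ is an
eigenvector of $E$ with eigenvalue $1$. Being real, it is also one of $\bar E$.
Let $P$ be the component of $\varphi$ on which $E$ and $\bar E$ both act with
eigenvalue $1$. Then $P$ is real, lies in $(\varphi)$, and has the same part of
lowest degree as $\varphi$. So $\varphi=uP$ with $u(0)=1$, and $P$ satisfies
\eqref{aniso}.

Applying \eqref{aniso} to the axes, we find that $\lambda_j=1/m_j$ with $m_j$ a
positive integer. Hence $P$ is a polynomial satisfying \eqref{balanced}.
Applying \eqref{aniso} to the curves $(s^{m/m_j}\xi_j)_j$, we find that
$P(\xi,\bar\xi)\ne0$ for $\xi\ne0$. As before we may assume that $P$ is
positive, and $\rho-\rho_0$ has only terms of weight $>2$.

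The field $V$ commutes with $E$, so it has weight $0$. The part of lowest weight
of $X$ is therefore $wV+\beta w^2\dd_w$ for some $\beta\in\C$. It is an
infinitesimal automorphism of the model, that is,
\[
\frac{\beta w^2-\bar\beta\tau^2}{2i}=w\,VP+\tau\,\bar VP\qquad
\text{when }w-\tau=2iP .
\]
Taking $z=\chi=0$ shows that $\beta$ is real, and taking $\tau=0$ shows that
$VP=\beta P$. So $V-\beta E$ annihilates the coefficients of $P$, which generate
$I$. By (F3), $V=\beta E$. Thus $\beta\ne0$, and the part of lowest weight of $X$
is $\beta X_2$.
\end{proof}

\section{Rigidity of balanced models; conclusion of the proof of Theorem
\ref{formal}}\label{sec-rigid}

Fix the balanced model $\rho_0=0$ given by Proposition \ref{caseone} or
\ref{casetwo}. Let $\mathcal J\subset\C[Z,\zeta]$ be the space of all polynomials
\[
Y\rho_0+\bar Y'\rho_0+h\rho_0,
\]
where $Y,Y'$ are polynomial vector fields in $Z$ and $h\in\C[Z,\zeta]$. The
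quotient $\mathcal H=\C[Z,\zeta]/\mathcal J$ is graded by weight:
$\mathcal H=\bigoplus_{\kappa\ge0}\mathcal H_\kappa$. Taking for $Y$ and $Y'$
multiples of $\dd_w$, we see that $\mathcal J$ contains $\C[Z]$ and
$\C[\zeta]$. In particular $\mathcal H_0=0$.

Let $V$ be a polynomial vector field with $(V+\bar V)\rho_0=c_V\rho_0$. We set
\[
V*\psi=(V+\bar V)\psi-c_V\psi=\rho_0\,(V+\bar V)(\psi/\rho_0).
\]
This is a representation of the real Lie algebra of all such fields. It
preserves $(\rho_0)$, and $V*(Y\rho_0)=[V,Y]\rho_0+(Yc_V)\rho_0$. So it preserves
$\mathcal J$ and acts on $\mathcal H$.

This Lie algebra contains $\dd_w$, the field $X_2$ (with $c_{X_2}=w+\tau$), and
the field $G=E+2w\dd_w$, which acts on $\mathcal H_\kappa$ as multiplication by
$\kappa-2$. In the case \eqref{X1} it also contains $X_1$ (with
$c_{X_1}=2i(z_1-\chi_1)$) and $U_1=i\dd_{z_1}+2z_1\dd_w$, which has weight $-1$.
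Writing $U_2=\dd_w$, we have by direct computation
\begin{equation}\label{brackets}
[U_2,X_2]=G,\qquad [U_1,X_1]=-2G,\qquad [X_1,X_2]=0 .
\end{equation}

\begin{Lem}\label{injective}
For $\kappa>2$, the action of $X_2$ on $\mathcal H_\kappa$ is injective. In the
case \eqref{X1}, so is the action of $X_1$.
\end{Lem}

\begin{proof}
Let $k\in\{1,2\}$, and let $\psi\in\mathcal H_\kappa$ be nonzero with
$X_k*\psi=0$. Let $\psi_j\in\mathcal H_{\kappa-jk}$ be obtained by applying $U_k$
to $\psi$ $j$ times. By \eqref{brackets} and induction, $X_k*\psi_j$ is a nonzero
constant times
\[
j\Big(\kappa-2-\frac{(j-1)k}2\Big)\psi_{j-1}.
\]
Let $j$ be the least index with $\psi_j=0$. Then $\kappa-2=(j-1)k/2$, and
$\psi_{j-1}$ is a nonzero element of $\mathcal H_{4-\kappa}$. Hence
\begin{equation}\label{four}
\kappa<4 .
\end{equation}

Suppose that $k=2$ and $\kappa>2$. Then $\kappa=3$ and $j=2$. The class
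$\psi_1\in\mathcal H_1$ is not zero, and $X_2*(X_2*\psi_1)=0$. It is represented
by a polynomial $p=\sum_{0<\alpha<1}p_\alpha(z,\chi)$, where $p_\alpha$ has
weight $\alpha$ in $z$ and weight $1-\alpha$ in $\chi$. We compute
\begin{align*}
X_2*p_\alpha&=-\big((1-\alpha)w+\alpha\tau\big)p_\alpha,\\
X_2*(X_2*p_\alpha)&=-\alpha(1-\alpha)(w-\tau)^2p_\alpha .
\end{align*}
So $(w-\tau)^2\sum\alpha(1-\alpha)p_\alpha\in\mathcal J$. Consider the projection
onto the monomials whose weights in $z$ and in $\chi$ are both nonintegral. By
\eqref{balanced}, it annihilates $Y\rho_0$ and $\bar Y'\rho_0$, and it commutes
with multiplication by $\rho_0$. It follows that $\rho_0$ divides
$(w-\tau)^2\sum\alpha(1-\alpha)p_\alpha$. Substituting $w-\tau=2iP$ gives $p=0$,
a contradiction. This proves the first assertion.

Suppose that $k=1$ and $\kappa>2$. By what we have just shown, $X_2*\psi$ is a
nonzero element of $\mathcal H_{\kappa+2}$. By \eqref{brackets} it is annihilated
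by $X_1$. This contradicts \eqref{four}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{formal}$]
By Propositions \ref{caseone} and \ref{casetwo}, the $2$-jet of $X$ is not zero
and $(\M,X)$ is prepared. We may assume that the part of lowest weight of $X$ is
$X_k$, where $k=1$ or $2$. Suppose that
\[
\rho=\rho_0+\psi+(\text{terms of weight}>\kappa),
\]
where $\psi$ is real and of weight $\kappa>2$. The part of lowest weight of the
series $c$ in \eqref{tangent} is $c_{X_k}$. The terms of weight $\kappa+k$ in
\eqref{tangent} give
\[
X_k*\psi=c'\rho_0-(X'+\bar X')\rho_0\in\mathcal J,
\]
where $c'$ and $X'$ are the parts of weight $\kappa+k-2$ of $c$ and $X$. By Lemma
\ref{injective}, $\psi\in\mathcal J$. Taking real parts, we can write
$\psi=(Y+\bar Y)\rho_0+h\rho_0$, where $Y$ and $h$ have weight $\kappa-2>0$ and
$h$ is real.

Make the substitution $Z\mapsto Z-Y(Z)$ and multiply $\rho$ by $1-h$. This
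removes $\psi$, and it changes neither $\rho_0$ nor the part of lowest weight of
$X$. The possible weights form a discrete set, so by repeating this step we make
$\kappa$ tend to infinity. The composed substitutions and the product of the
units converge formally, and in the limit $\rho=\rho_0$.
\end{proof}

\section{Proofs of Theorems \ref{jets}--\ref{analytic} and of Corollary
\ref{cartan}}

Let $\M$ be the formal hypersurface attached to $(M,0)$. If $H\in\Aut(M,0)$, the
mapping $(H,\bar H)$ preserves the ideal $(\rho)$. By (F4), the semisimple and
unipotent parts of $H$ belong to $\Aut(M,0)$, and the unipotent part is $\exp X$
for a nilpotent infinitesimal automorphism $X$.

\begin{proof}[Proof of Theorem $\ref{jets}$]
If $H_1$ and $H_2$ have the same $2$-jet, then $H=H_2^{-1}\circ H_1$ lies in
$\Aut(M,0)$ and has the $2$-jet of the identity. So $H=\exp X$, where $X$ is an
infinitesimal automorphism whose $2$-jet is zero. By Theorem \ref{formal},
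$X=0$.
\end{proof}

For $H\in\Aut(M,0)$, let $\lambda(H)$ be the value at $0$ of the real unit
$\rho(H,\bar H)/\rho$. This is a homomorphism to $\R\setminus\{0\}$, and
$\lambda(H)$ is an eigenvalue of $H'(0)$.

\begin{Lem}\label{hyperbolic}
If $H\in\Aut(M,0)$ and $H'(0)$ has an eigenvalue of modulus different from $1$,
then $|\lambda(H)|\ne1$ and $M$ is formally equivalent to a model.
\end{Lem}

\begin{proof}
Choose coordinates in which the semisimple part of $H$ is diagonal, with
eigenvalues $\lambda_j$. Give $Z_j$ and $\zeta_j$ the weight $\log|\lambda_j|$.
The linear part of $\rho$ has weight $\omega=\log|\lambda(H)|$. By (F4), the part
of $\rho$ of weight $\omega$ is a real generator of $(\rho)$, and we replace
$\rho$ by it. We can then take $w=2i\rho(Z,0)$ in place of one of the coordinates
of weight $\omega$. Let $z_1,\dots,z_n$ be the other coordinates.

Every monomial of $\rho-(w-\tau)/2i$ now involves both $Z$ and $\zeta$. Since the
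$z_j$-axis does not lie in $\M$, some monomial $z_j^d\chi_j^{d'}$ with
$d,d'\ge1$ occurs in $\rho$. So $z_j$ has weight $\omega/k_j$, with
$k_j=d+d'\ge2$. The weights are not all zero, hence $\omega\ne0$. A monomial of
weight $\omega$ involving both $Z$ and $\zeta$ cannot contain $w$ or $\tau$, and
there are only finitely many such monomials. Thus $\rho$ defines a model.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{structure}$]
Assume that $M$ is not formally equivalent to a balanced model. By Theorem
\ref{formal}, every element of $\Aut(M,0)$ is semisimple. In particular, it is
determined by its $1$-jet.

The invertible $l$-jets which preserve $(\rho)$ modulo terms of degree $>l$ form
a real algebraic group. For fixed $k\ge1$, the images of these groups in the
group of $k$-jets are closed semialgebraic subgroups which decrease with $l$.
Each has finitely many components, so for large $l$ they are all equal to one
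group $G_k$. The projections $G_{k+1}\to G_k$ are surjective, and $\Aut(M,0)$ is
the inverse limit of the $G_k$. By $1$-jet determination these projections are
also injective, so they are isomorphisms of Lie groups. Hence $H\mapsto H'(0)$
is an isomorphism of topological groups from $\Aut(M,0)$ onto $G_1$.

Let $K$ be the subgroup on which $|\lambda|=1$. It is semialgebraic in $G_1$, so
it has finitely many components. By Lemma \ref{hyperbolic}, each of its elements
is diagonalizable with eigenvalues of modulus $1$, and so generates a relatively
compact subgroup. A noncompact Lie group with finitely many components contains
a closed subgroup isomorphic to $\R$ (see \cite{Iw}). Therefore $K$ is compact.
Following Bochner, we put
\begin{equation}\label{average}
\Psi(Z)=\int_KH'(0)^{-1}H(Z)\,dH,
\end{equation}
where $dH$ is the normalized Haar measure. Then $\Psi$ is tangent to the
identity, and $\Psi\circ H=H'(0)\Psi$ for all $H\in K$.

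In case (i), $\Aut(M,0)=K$ by Lemma \ref{hyperbolic}. The linearized group
preserves a Hermitian inner product and the complex tangent space of $M$ at $0$.
It acts on the orthogonal line by $\lambda(H)=\pm1$. This proves (i).

In case (ii), we may assume that $M$ is a model. Since $\lambda(\delta_t)=t$,
each automorphism is uniquely the product of a dilation and an element of $K$.
For $H\in K$, the mappings $\delta_t\circ H\circ\delta_t^{-1}$ lie in $K$, so each
of their Taylor coefficients is bounded for $0<t<\infty$. Each coefficient is
also a constant times a power of $t$. Hence $H$ commutes with the dilations. So
does $\Psi$, which therefore linearizes the whole group. This proves (ii).

The last assertions of the theorem follow from (i), (ii), and the existence of
the automorphisms $\delta_t$ and \eqref{moebius}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{analytic}$]
By \cite{JAMS}, a formal equivalence between two real-analytic hypersurfaces
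which contain no complex curve through the origin is convergent. This applies to
the elements of $\Aut(M,0)$. It also applies to a formal equivalence of $M$ with
a model, since such a model contains no curve. It remains to show that
\eqref{average} converges.

Let $K_j$ be the set of those $H=\sum H_\alpha Z^\alpha$ in $K$ with
$|H_\alpha|\le j^{|\alpha|}$ for all $\alpha$. These closed sets cover $K$. By
Baire's theorem one of them has an interior point, and finitely many of its
translates cover the compact group $K$. So the elements of $K$ are holomorphic
and uniformly bounded on a common neighborhood of $0$, and $\Psi$ is holomorphic
there.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cartan}$]
By \cite{DF}, $\dd\Omega$ contains no complex curve. Near $p$, the mapping $F$
restricts to a smooth CR diffeomorphism of $\dd\Omega$. Such a diffeomorphism
extends holomorphically to a neighborhood of $p$ \cite{BJT}. By Theorem
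\ref{jets} its Taylor series is that of the identity. Hence $F$ is the identity
near $p$, and so on all of $\Omega$.
\end{proof}

\end{document}
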